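\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\tr}{tr}

\title{Stable recovery of potentials from\\ particle densities in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let
$$H_v=\sum_{i=1}^N\big(-\Delta_{x_i}+v(x_i)\big)+\sum_{i<j}w(x_i-x_j)$$
be the Hamiltonian of $N$ fermions in three dimensions, with an interaction $w$ that may be Coulombic. One is given the one-particle density $\rho$ of a ground state or Gibbs state and wishes to recover the potential $v$. We prove a quantitative form of the uniqueness theorems of Hohenberg, Kohn and Mermin. On the torus, and for strictly positive densities, the map $\rho\mapsto v$ obeys a Lipschitz estimate from $H^1$ to $H^{-1}$. The estimate is uniform down to zero temperature and needs no hypothesis on spectral gaps or degeneracy. On $\R^3$ we obtain a H\"older estimate with sharp exponent. At positive temperature we deduce that $v\mapsto\rho$ is an analytic diffeomorphism from the periodic $L^2$-potentials, modulo constants, onto the positive $H^2$-densities. In particular the exact thermal exchange-correlation functional is analytic. In the continuum, such results were available only in dimension one. The proofs adapt a spectral pseudo-linearisation argument that Nickl introduced for diffusions observed at low frequency.
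\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The electrons in a molecule or a solid are described by the Schr\"odinger operator
\begin{equation}\label{ham}
H_v=\sum_{i=1}^N\big(-\Delta_{x_i}+v(x_i)\big)+\sum_{1\le i<j\le N}w(x_i-x_j),
\end{equation}
acting on antisymmetric wave functions. The positions $x_i$ range over $\R^3$ or over the periodic cell $\T=\R^3/\mathbb Z^3$. The interaction $w$ is known, and the external potential $v$ distinguishes one system from another. At inverse temperature $\beta<\infty$ the system is in the Gibbs state $e^{-\beta H_v}/\tr e^{-\beta H_v}$. At $\beta=\infty$ it is in a ground state, or in a mixture of ground states. In either case its \emph{density} $\rho(x)$ is the expected number of particles per unit volume at $x$.

Density functional theory rests on the discovery of Hohenberg and Kohn \cite{HK64}, extended to $\beta<\infty$ by Mermin \cite{M65}, that $\rho$ determines $v$ up to an additive constant. Rigorous versions are in \cite{L83,G19,LLS}, and in \cite{C26} for strictly positive densities. The argument gives no modulus of continuity, and the theory as it is used needs a good deal more than uniqueness. The Kohn--Sham scheme \cite{KS65} evaluates the map $\rho\mapsto v$ for two different interactions at the same density. Perturbation theory \cite{GL93} expands this map in the strength of the interaction. Reference potentials are computed by inverting densities that are known only approximately. All of this presumes that the inverse problem $\rho\mapsto v$ is well posed.

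On lattices there is a satisfactory theory \cite{K83,CCR85}. In the continuum, the results in the $L^p$-framework of Lieb \cite{L83} are mostly negative. The universal functional is nowhere continuous \cite{La07}, and the linearised forward map is compact \cite{G21}, so that the implicit function theorem does not apply (see also \cite{LLS}). One remedy is to regularise the problem \cite{KETH14}, but the resulting stability constants blow up when the regularisation is removed. Another is to use Sobolev topologies, as proposed in \cite{La07}, and in \emph{one} space dimension this has recently succeeded. Building on \cite{S24}, Carvalho Corso and Laestadius \cite{CL25} proved that for spinless ground states on an interval the map $\rho\mapsto v$ is locally Lipschitz and analytic from $H^1$ to $H^{-1}$. In their setting ground states are simple and $H^1$ is an algebra. Both facts fail in three dimensions, and we know of no stability estimate for the unregularised many-body problem there. Our first result provides one. It covers the Coulomb interaction and the potentials of point nuclei.

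\begin{theorem}\label{t1}
Let $0<\beta_0\le\beta\le\infty$. Let $v,v'\in L^2(\T)$ have mean zero, and let $\rho,\rho'$ be densities of equilibrium states of $H_v,H_{v'}$ at inverse temperature $\beta$. Suppose that $\rho,\rho'\ge1/L$ and $\|\rho\|_{H^2},\|\rho'\|_{H^2}\le L$. Then
$$\|v-v'\|_{H^{-1}}\le C\|\rho-\rho'\|_{H^1},$$
where $C$ depends only on $L,\beta_0,N,w$ and the number of spin states.
\end{theorem}

See Theorems \ref{stab} and \ref{apriori} for details, and Theorem \ref{whole} for $\R^3$. Ground states may be degenerate, and no bound on the potentials is assumed.

At positive temperature one can ask for a complete description of the correspondence between $v$ and $\rho$. Eschrig \cite{E10} argued formally that the thermal functional on the three-dimensional torus is differentiable at the densities of Gibbs states, without identifying these densities. Sutter, Penz, Ruggenthaler, van Leeuwen and Giesbertz \cite{S25} identified them in dimension one and proved G\^ateaux differentiability there. Our second result settles the question in dimension three, for a fixed number of particles.

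\begin{theorem}\label{t2}
Let $\beta<\infty$. The map sending $v$ to the density of the Gibbs state of $H_v$ is a real analytic diffeomorphism
$$\Big\{v\in L^2(\T):\int v=0\Big\}\longrightarrow\Big\{\rho\in H^2(\T):\ \min\rho>0,\ \int\rho=N\Big\}.$$
\end{theorem}

See Theorem \ref{analytic}, which also gives a local version at simple ground states. The set on the right does not depend on $w$. Hence every interacting Gibbs state on $\T$ has a Kohn--Sham potential, unique up to a constant and analytic in $v$. In contrast, a recent preprint \cite{O26} constructs a Coulomb ground state on $\R^3$ that has no Kohn--Sham potential in $L^{3/2}+L^\infty$.

The idea behind the proofs comes from statistics. Nickl \cite{N24} recovers the diffusivity $f$ of a diffusion from the operator $e^{D\nabla\cdot(f\nabla)}$ at one fixed time $D$. He expands the difference of two such operators in their two eigenbases. He then observes that, when this `pseudo-linearisation' identity is tested on a fixed eigenfunction, its coefficients decay only like the inverse of the other eigenvalue. So the infinitely smoothing semigroup costs only finitely many derivatives, and what remains is to invert a transport operator (Section 3.2.2 and Theorem 6 in \cite{N24}). A Gibbs state is also a semigroup at one fixed time, and we follow the same route.

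Three new difficulties arise. First, we observe only a marginal of the diagonal of the kernel. We deal with this by pairing the identity with $v'-v$, which turns it into a sum of squares. Second, the eigenfunctions live in $3N$ dimensions, and nothing like the `hot spots' hypothesis of \cite{N24} is available for them. We use a test function that moves a single particle, which produces a transport operator whose coefficient is $\rho$ itself. Third, Theorems \ref{t1} and \ref{t2} need a bound for $v$ in terms of $\rho$ alone. We obtain it from an argument in the regularity theory of harmonic maps into spheres \cite{SU84,KS24}.

Our constants depend on $N$, so the results do not address the thermodynamic limit. At zero temperature we study the stability and regularity of the inverse map, and not the global description of its domain.

\section{Main results}

Let $\cO$ be $\T$ or $\R^3$. Fix the number $N\ge1$ of particles and the number $q\ge1$ of spin states, and let $\mathfrak H=\bigwedge^NL^2(\cO;\C^q)$. The interaction $w$ is a real even function on $\cO$, of any sign, such that
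\begin{equation}\label{hardy}
\|w\phi\|_{L^2}\le\kappa\|\phi\|_{H^1}\quad\text{for all }\phi\in H^1(\cO).
\end{equation}
By Hardy's inequality this holds for $1/|x|$ and for the periodic Coulomb potential. Potentials are real functions in Kato's class $\cV=L^2(\cO)+L^\infty(\cO)$, which on the torus is just $L^2(\T)$. We write (\ref{ham}) as
$$H_v=T+W+\hat v,\qquad T=-\sum_i\Delta_{x_i},\quad W=\sum_{i<j}w(x_i-x_j),\quad\hat v=\sum_iv(x_i).$$

Fix $\beta_0\in(0,\infty)$ and let $\beta\in[\beta_0,\infty]$. On $\R^3$ we allow only $\beta=\infty$. The free energy is
$$E(v)=-\beta^{-1}\log\tr e^{-\beta H_v}\quad(\beta<\infty),\qquad E(v)=\inf\operatorname{spec}H_v\quad(\beta=\infty).$$
For $\beta<\infty$ the \emph{equilibrium state} of $v$ is $\Gamma=e^{-\beta(H_v-E(v))}$. For $\beta=\infty$ an equilibrium state is any operator $\Gamma\ge0$ of trace one with range in $\ker(H_v-E(v))$. Its density $\rho$ is defined by $\int u\rho=\tr(\hat u\Gamma)$ for bounded $u$, and we call $\rho$ an \emph{equilibrium density} of $v$. The variational principles of Gibbs and of Rayleigh--Ritz give
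\begin{equation}\label{gap}
\cD:=E(v)-E(v')+\int(v'-v)\rho\ \ge0\qquad\text{for all }v'\in\cV.
\end{equation}
If $\rho'$ is an equilibrium density of $v'$, then exchanging the roles of $v$ and $v'$ shows that
\begin{equation}\label{sym}
\cD\le\int(v'-v)(\rho-\rho').
\end{equation}

We write $H^k$ for the usual Sobolev spaces, $H^{-1}(\Omega)$ for the dual of $H^1_0(\Omega)$, and $L^2_0$ for the real functions of mean zero in $L^2(\T)$. A norm without subscript is an $L^2$-norm or an operator norm. We set
$$\cR=\Big\{\rho\in H^2(\T):\min\rho>0,\int\rho=N\Big\},\qquad\cR_L=\big\{\rho\in\cR:\rho\ge1/L,\ \|\rho\|_{H^2}\le L\big\}.$$
Since $H^2(\T)\subset C(\T)$, the set $\cR$ is open and convex in a closed affine subspace of $H^2$. All constants may depend on $N,q,\kappa,\beta_0$ without further mention.

\subsection{Stability estimates}

The basic inequality says that the energy defect $\cD$ controls the difference of the forces exerted on the particles. For $u\in\cV$ define
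$$\|\rho\nabla u\|_{H^{-2}}=\sup\Big\{\int u\,\nabla\cdot(\rho X):\ X\in H^2(\cO;\R^3),\ \|X\|_{H^2}\le1\Big\}.$$

\begin{theorem}\label{stab}
Let $\|v\|_\cV,\|v'\|_\cV\le L$, let $\rho$ be an equilibrium density of $v$, and let $\cD$ be as in (\ref{gap}). Then
\begin{equation}\label{force}
\|\rho\nabla(v'-v)\|_{H^{-2}}^2\le C\cD .
\end{equation}
If in addition $\cO=\T$, $v,v'\in L^2_0$ and $\rho\ge1/L$, then
\begin{equation}\label{coercive}
\|v'-v\|_{H^{-1}}^2\le C\cD .
\end{equation}
The constant $C=C(L)$ does not depend on $\beta\in[\beta_0,\infty]$.
\end{theorem}

On the torus the bound on the potentials can be read off from the densities.

\begin{theorem}\label{apriori}
If $v\in L^2_0$ has an equilibrium density $\rho\in\cR_L$, then $\|v\|_{L^2}\le C$, where $C=C(L)$ does not depend on $\beta\in[\beta_0,\infty]$.
\end{theorem}

Theorem \ref{t1} follows from Theorem \ref{apriori}, (\ref{coercive}) and (\ref{sym}), because the right side of (\ref{sym}) is at most $\|v-v'\|_{H^{-1}}\|\rho-\rho'\|_{H^1}$.

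On $\R^3$ the density is never bounded below. Inequality (\ref{force}) needs no such bound, and it has the following local consequence.

\begin{theorem}\label{whole}
Let $\cO=\R^3$ and $\|v\|_\cV,\|v'\|_\cV\le L$, and let $\rho,\rho'$ be ground state densities of $v,v'$. Let $\Omega$ be a bounded connected open set with smooth boundary on which $\rho\ge1/L$. Then
\begin{equation}\label{holder}
\inf_{c\in\R}\|v-v'-c\|_{H^{-1}(\Omega)}\le C(L,\Omega)\,\|\rho-\rho'\|_{L^1\cap L^2}^{1/2}.
\end{equation}
If $v=v'$ outside a compact set $\Omega_0\subset\Omega$, then
\begin{equation}\label{liploc}
\|v-v'\|_{H^{-1}(\R^3)}\le C(L,\Omega,\Omega_0)\,\|\rho-\rho'\|_{H^1(\Omega)}.
\end{equation}
\end{theorem}

\begin{remark}[Sharpness]
Let $N=1$ and $v=-2/|x|$, with ground state $\psi\propto e^{-|x|}$. Take $0\ne\zeta\in C_c^\infty(\Omega)$ and put $\phi_k=k^{-2}\zeta\sin(kx^{(1)})$, where $x^{(1)}$ is the first coordinate. Then $e^{\phi_k}\psi$ is a ground state for
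$$v'=v+\Delta\phi_k+2\nabla\log\psi\cdot\nabla\phi_k+|\nabla\phi_k|^2=v-\zeta\sin(kx^{(1)})+O(1/k).$$
Testing against $k^{-1}\partial_1(\zeta\cos(kx^{(1)}))$ shows that the left sides of (\ref{holder}) and (\ref{liploc}) are at least $c/k$ for large $k$. On the other hand $\|\rho-\rho'\|_{L^1\cap L^2}=O(k^{-2})$ and $\|\rho-\rho'\|_{H^1}=O(k^{-1})$. So the exponents in both estimates are optimal.
\end{remark}

\subsection{Analyticity and range of the map $v\mapsto\rho$}

From now on in this section $\cO=\T$ and $\beta$ is fixed. We replace $w$ by $\alpha w$ with a coupling constant $\alpha\in\R$. When the equilibrium density is unique we denote it by $\rho_{v,\alpha}$.

\begin{theorem}\label{analytic}
A) Let $\beta<\infty$. Then $(v,\alpha)\mapsto(\rho_{v,\alpha},\alpha)$ is a real analytic diffeomorphism from $\cU=L^2_0\times\R$ onto $\cR\times\R$. Moreover, for $\rho_{v,\alpha},\rho_{v',\alpha}\in\cR_L$ and some $C=C(L,\alpha,\beta)$,
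\begin{equation}\label{twosided}
C^{-1}\|v-v'\|_{H^{-1}}\le\|\rho_{v,\alpha}-\rho_{v',\alpha}\|_{H^1}\le C\|v-v'\|_{H^{-1}}.
\end{equation}

B) Let $\beta=\infty$, and let $\cU$ be the set of $(v,\alpha)\in L^2_0\times\R$ for which the ground state is simple and has a strictly positive density. Then $\cU$ is open, and $(v,\alpha)\mapsto(\rho_{v,\alpha},\alpha)$ is a real analytic diffeomorphism from $\cU$ onto an open subset of $\cR\times\R$.
\end{theorem}

Part A) contains Theorem \ref{t2}, and (\ref{twosided}) shows that the norms in Theorem \ref{t1} are matched exactly. Part B) says that every density $H^2$-close to the positive density of a simple ground state is again of this kind. This is the continuum version of Kohn's lattice theorem \cite{K83}. There is no conflict with the compactness found in \cite{G21}, where densities carry a weaker norm.

\begin{remark}[Local quantum equilibria]
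Take $N=q=1$ and use the additive constant in the potential to adjust the mass. Part A) then says that every strictly positive $n\in H^2(\T)$ is the diagonal of the kernel of $e^{\Delta-A}$ for exactly one real $A\in L^2(\T)$. This is the inverse problem, for the density constraint, that underlies the moment closure of Degond and Ringhofer \cite{DR03}. It was solved in dimension one in \cite{MP10}. In higher dimensions, \cite{DP22} characterises the constrained minimiser of the free energy on $\R^d$ by a self-consistent equation.
\end{remark}

\subsection{Consequences for Kohn--Sham theory}

Write $v(\rho,\alpha)$ for the inverse map in Theorem \ref{analytic}. Following \cite{L83}, the universal functional is
$$F(\rho,\alpha)=\sup_{v\in L^2(\T)}\Big\{E(v)-\int v\rho\Big\},$$
where $E$ is computed with the interaction $\alpha w$. The Hartree-exchange-correlation functional is $F(\rho,1)-F(\rho,0)$, and its potential is $v_{Hxc}(\rho)=v(\rho,0)-v(\rho,1)$.

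\begin{corollary}\label{cF}
A) In both cases of Theorem \ref{analytic}, $F$ is real analytic on the image of $\cU$, and its derivative in $\rho$ is $-v(\rho,\alpha)$.

B) Let $\beta=\infty$, fix $\alpha$, and let $\rho\in\cR_L$ be any ground state density of $v\in L^2_0$. Then for all $\rho'\in\cR_L$,
$$0\le F(\rho',\alpha)-F(\rho,\alpha)+\int v(\rho'-\rho)\le C(L,\alpha)\|\rho'-\rho\|_{H^1}^2 .$$
In particular $F(\cdot,\alpha)$ is Fr\'echet differentiable on $\cR$ at $\rho$, even if the ground state is degenerate.
\end{corollary}

By part A) and Theorem \ref{analytic}, the G\"orling--Levy expansions \cite{GL93} of $F(\rho,\alpha)$ and $v(\rho,\alpha)$ in powers of $\alpha$ converge for small $|\alpha|$. For $\beta<\infty$ this holds at every $\rho\in\cR$. For $\beta=\infty$ it holds at every $\rho\in\cR$ that comes from a simple non-interacting ground state.

A density computed or estimated from data need not come from any potential. The next result shows that maximising Lieb's dual objective over a ball is stable under such errors.

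\begin{corollary}\label{cnoise}
Let $v\in L^2_0$ with $\|v\|\le L$ have an equilibrium density $\rho\ge1/L$. For an arbitrary real $\tilde\rho\in H^1(\T)$, let $\tilde v$ maximise $E(y)-\int y\tilde\rho$ over $\{y\in L^2_0:\|y\|\le L\}$. Then $\|\tilde v-v\|_{H^{-1}}\le C(L)\|\tilde\rho-\rho\|_{H^1}$.
\end{corollary}

Convergence of the Kohn--Sham iteration with the exact functional was discussed in \cite{WSBW13}, and for a regularised finite-dimensional problem in \cite{PLTR19}. We obtain local convergence in the continuum, without regularisation.

\begin{corollary}\label{cKS}
Let $\beta<\infty$ and $v\in L^2_0$. The Kohn--Sham equation $y=v+v_{Hxc}(\rho_{y,0})$ has exactly one solution $y_*\in L^2_0$, and $\rho_{y_*,0}=\rho_{v,1}$. The damped iteration
$$y_{k+1}=(1-t)y_k+t\big(v+v_{Hxc}(\rho_{y_k,0})\big)$$
is well defined for every $y_0\in L^2_0$. For each small enough $t>0$ it converges to $y_*$ geometrically in $L^2$, for all $y_0$ in a neighbourhood of $y_*$.
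\end{corollary}

\section{Proofs}

\subsection{Analytical background: many-body operators and their states}

\subsubsection{Operator bounds}

Let $\|v\|_\cV\le L$. By (\ref{hardy}) we have $\|W\Phi\|\le C\|\Phi\|_{H^1}$. In three dimensions $\|\phi\|_\infty\le\epsilon\|\Delta\phi\|+C_\epsilon\|\phi\|$ for every $\epsilon>0$. Hence $W+\hat v$ is $T$-bounded with relative bound zero, uniformly in $v$. By the Kato--Rellich theorem and the corresponding form bound (Section X.2 in \cite{RS75}), $H_v$ is self-adjoint on $H^2\cap\mathfrak H$ and
\begin{equation}\label{kato}
\tfrac12T-C\le H_v\le2T+C,\qquad\|\Phi\|_{H^2}\le C(\|H_v\Phi\|+\|\Phi\|),\qquad C=C(L).
\end{equation}
On the torus, counting lattice points shows that the eigenvalues $t_1\le t_2\le\dots$ of $T$ on $\mathfrak H$ satisfy
\begin{equation}\label{weyl}
1+t_j\ge c\,j^{2/(3N)}.
\end{equation}
Since $E(v)$ is non-decreasing in $\beta$, these bounds give $|E(v)|\le C(L)$ for all $\beta\in[\beta_0,\infty]$. The same bound holds on $\R^3$ by (\ref{kato}). On the torus, the min-max principle shows that the eigenvalues $\lambda_1\le\lambda_2\le\dots$ of $H_v-E(v)$ obey
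\begin{equation}\label{eig}
\max(0,\tfrac12t_j-C)\le\lambda_j\le2t_j+C .
\end{equation}

\subsubsection{States as vector-valued functions}

An equilibrium state has the form $\Gamma=\sum_jp_j|\psi_j\rangle\langle\psi_j|$ with orthonormal eigenvectors $\psi_j$ of $H_v$. For $\beta<\infty$ these form a basis and $p_j=e^{-\beta\lambda_j}$. We encode $\Gamma$ in the unit vector
$$\Psi=(\sqrt{p_j}\,\psi_j)_j\in\ell^2(\mathfrak H),$$
on which all operators act componentwise. For $\beta=\infty$ we have $(H_v-E(v))\Psi=0$, and otherwise $\|(H_v-E(v))\Psi\|^2\le\sum_j\lambda_j^2e^{-\beta_0\lambda_j}$. So (\ref{kato})--(\ref{eig}) give
\begin{equation}\label{psiH2}
\|\Psi\|_{H^2}\le C(L).
\end{equation}
Let $P(x_1,\dots,x_N)$ be the joint probability density of the positions, that is, the sum of $p_j|\psi_j|^2$ over $j$ and over all spins.

We also regard $\Psi$ as a function of $x=x_1$ with values in the Hilbert space $\HH$ that carries all the other variables, the spins and the index $j$. We write $|a|$ for the norm of $\HH$ and $(a,b)=\operatorname{Re}\langle a,b\rangle_\HH$. Then
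$$\rho(x)=N|\Psi(x)|^2 .$$
The embeddings $H^1\subset L^3\cap L^6$ and $H^2\subset C_b$ hold for $\HH$-valued functions on $\cO$. Pointwise products are therefore bounded from $H^2\times H^k$ to $H^k$ for $k=0,1,2$. In particular $\|\rho\|_{H^2}\le C(L)$.

\subsection{A pseudo-linearisation identity for Gibbs states}

Let $\beta<\infty$ and $u=v'-v$. Put $H=H_v-E(v)$ and $H'=H_{v'}-E(v')$, with eigenpairs $(\psi_j,\lambda_j)$ and $(\psi'_k,\lambda'_k)$. Their difference is the multiplication operator
$$U=H'-H=\hat u+E(v)-E(v').$$
Since $\langle\psi'_k,U\psi_j\rangle=(\lambda'_k-\lambda_j)\langle\psi'_k,\psi_j\rangle$, we have
\begin{equation}\label{pseudo}
(e^{-\beta H}-e^{-\beta H'})\psi_j=\sum_kb_{jk}\langle\psi'_k,U\psi_j\rangle\psi'_k,\qquad b_{jk}=\int_0^\beta e^{-(\beta-t)\lambda_j}e^{-t\lambda'_k}\,dt .
\end{equation}
This is the identity of Section 3.2.2 in \cite{N24}, written for our operators. For $H=H'$ the $b_{jk}$ are the weights of the Duhamel two-point function \cite{DLS78}.

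The operators $Ue^{-\beta H}$ and $Ue^{-\beta H'}$ are trace class by (\ref{kato})--(\ref{eig}). Take the inner product of (\ref{pseudo}) with $U\psi_j$ and sum over $j$. On the left the constant in $U$ cancels, because both states have trace one. We obtain
\begin{equation}\label{squares}
\int u(\rho-\rho')=\sum_{j,k}b_{jk}\,|\langle\psi'_k,U\psi_j\rangle|^2 .
\end{equation}

\begin{lemma}\label{resid}
In the setting of Theorem \ref{stab}, let $u=v'-v$ and let $\Psi$ encode an equilibrium state of $v$ with density $\rho$. There is $c\in\R$ such that
$$|\langle\Phi,(\hat u+c)\Psi\rangle|^2\le C(L)\,\cD\,\|\Phi\|_{H^1}^2$$
for every sequence $\Phi=(\Phi_j)$ of wave functions, antisymmetric or not, with finite $H^1$-norm.
\end{lemma}

\begin{proof}
Put $a=1/\beta_0$, and first let $\beta<\infty$. All eigenvalues are non-negative, and $(1-e^{-x})/x\ge1/(1+x)$ for $x>0$. Therefore
$$b_{jk}\ge p_j\int_0^{\beta_0}e^{-t\lambda'_k}dt\ge\frac{p_j}{a+\lambda'_k},$$
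and (\ref{squares}) gives
\begin{equation}\label{res1}
\langle U\Psi,(H'+a)^{-1}U\Psi\rangle\le\int u(\rho-\rho').
\end{equation}
We apply this with $v'$ replaced by the midpoint $v''=v+u/2$, whose density we call $\rho''$. The right side becomes $\frac12\int u(\rho-\rho'')$. It is at most $\cD$, since (\ref{gap}) used twice gives
$$E(v')\le E(v'')+\tfrac12\int u\rho''\le E(v)+\tfrac12\int u\rho+\tfrac12\int u\rho''.$$

For $\beta=\infty$ define $H,H',U$ by the same formulae, with $v'$ itself. Then $H\Psi=0$, so $U\Psi=H'\Psi$. As $H'\ge0$,
$$\langle U\Psi,(H'+a)^{-1}U\Psi\rangle\le\langle\Psi,H'\Psi\rangle=\cD .$$

In both cases we have found $U$, equal to $\hat u$ or $\hat u/2$ plus a constant, and an operator $0\le H'\le2T+C$, such that $\langle U\Psi,(H'+a)^{-1}U\Psi\rangle\le\cD$. The vector $U\Psi$ is antisymmetric, and antisymmetrisation is a contraction on $H^1$. So we may assume that $\Phi$ is antisymmetric, and then the Cauchy--Schwarz inequality gives
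$|\langle\Phi,U\Psi\rangle|^2\le\cD\,\langle\Phi,(H'+a)\Phi\rangle\le C\cD\|\Phi\|_{H^1}^2$.
\end{proof}

\subsection{Proofs of stability estimates}

\subsubsection{Reduction to a transport operator and proof of Theorem \ref{stab}}

The test function below is the infinitesimal displacement of one particle along a vector field. The computation is that of the force balance used in time-dependent density functional theory \cite{RG84}. For $X\in H^2(\cO;\R^3)$ let
$$\Phi=2X(x_1)\cdot\nabla_{x_1}\Psi+(\nabla\cdot X)(x_1)\Psi .$$
A first derivative of $\Phi$, in any variable, is a sum of terms of the types $X\nabla^2\Psi$, $\nabla X\nabla\Psi$ and $(\nabla^2X)\Psi$. We bound them by H\"older's inequality in $x_1$, with exponents $(\infty,2)$, $(3,6)$ and $(2,\infty)$ respectively. With (\ref{psiH2}) this gives
\begin{equation}\label{phiH1}
\|\Phi\|_{H^1}\le C\|X\|_{H^2}\|\Psi\|_{H^2}\le C(L)\|X\|_{H^2}.
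\end{equation}
By the product rule,
$$\operatorname{Re}\langle\Phi,(\hat u+c)\Psi\rangle=\int_{\cO^N}\Big(c+\sum_iu(x_i)\Big)\nabla_{x_1}\cdot\big(X(x_1)P\big).$$
Each summand is integrable, because $\Phi$ and $u(x_i)\Psi$ are square integrable. For almost every $(x_2,\dots,x_N)$ the field $XP$ lies in $W^{1,1}(\cO)$ as a function of $x_1$, so its divergence has integral zero. Only the term $u(x_1)$ survives, and
\begin{equation}\label{transport}
\operatorname{Re}\langle\Phi,(\hat u+c)\Psi\rangle=\frac1N\int_\cO u\,\nabla\cdot(\rho X).
\end{equation}
Lemma \ref{resid}, (\ref{phiH1}) and (\ref{transport}) prove (\ref{force}).

Now let $\cO=\T$ and $\rho\ge1/L$. Then $\|1/\rho\|_{H^2}\le C(L)$. For $g\in H^1(\T)$ of mean zero, the field $X=\rho^{-1}\nabla\Delta^{-1}g$ solves $\nabla\cdot(\rho X)=g$ and satisfies $\|X\|_{H^2}\le C\|g\|_{H^1}$. As $u$ has mean zero, it follows that $\|u\|_{H^{-1}}\le C\|\rho\nabla u\|_{H^{-2}}$. This proves (\ref{coercive}). \qed

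\subsubsection{Proof of Theorem \ref{whole}}

We use Bogovskii's theorem (Section III.3 in \cite{Ga11}): for every $g\in H^1_0(\Omega)$ with $\int g=0$ there is $Y\in H^2_0(\Omega;\R^3)$ with $\nabla\cdot Y=g$ and $\|Y\|_{H^2}\le C(\Omega)\|g\|_{H^1}$. Let $u=v'-v$. Taking $X=Y/\rho$, extended by zero, we get
\begin{equation}\label{bog}
\Big|\int ug\Big|\le C\|\rho\nabla u\|_{H^{-2}}\|g\|_{H^1}
\end{equation}
for all such $g$. By the Hahn--Banach theorem the left side of (\ref{holder}) is then at most $C\|\rho\nabla u\|_{H^{-2}}$. By (\ref{sym}) we have $\cD\le CL\|\rho-\rho'\|_{L^1\cap L^2}$, so (\ref{force}) implies (\ref{holder}).

Suppose next that $u$ vanishes outside $\Omega_0$. Choose $\zeta\in C_c^\infty(\Omega)$ equal to one on $\Omega_0$, and $\eta\in C_c^\infty(\Omega\setminus\Omega_0)$ with $\int\eta=1$. For $f\in H^1(\Omega)$ apply (\ref{bog}) to $g=\zeta f-\eta\int\zeta f$. This gives
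$$\Big|\int uf\Big|\le C\|\rho\nabla u\|_{H^{-2}}\|f\|_{H^1(\Omega)},$$
so $\|u\|_{H^{-1}(\R^3)}\le C\|\rho\nabla u\|_{H^{-2}}$. The choice $f=\rho-\rho'$, with (\ref{force}) and (\ref{sym}), yields $\|\rho\nabla u\|_{H^{-2}}\le C\|\rho-\rho'\|_{H^1(\Omega)}$. This proves (\ref{liploc}). \qed

\subsection{Bounding the potential by the density: proof of Theorem \ref{apriori}}

In this subsection $\cO=\T$, $\rho\in\cR_L$, and \emph{no constant depends on $v$ or $\beta$}. We use (\ref{psiH2}) only to know that $\Psi\in H^2$. Adding a constant to $v$ does not change the state, and subtracting the mean does not increase the $L^2$-norm. So we may change the normalisation to
$$\int v\rho=0,$$
and it suffices to bound $\|v\|$ in this case. Let $h=-\Delta+v$ on $L^2(\T;\C^q)$, let $h_i$ be $h$ acting on the $i$-th particle, and let $H^0=\sum_ih_i=H_v-W$.

We need the following trial states, due to Harriman \cite{H81} and Lieb \cite{L83}. A proof is included in Section \ref{aux}.

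\begin{lemma}\label{slater}
For every $v\in L^2(\T)$ and every $\phi\in H^1(\T;\C^q)$ with $\|\phi\|=1$,
$$E(v)\le N\int v|\phi|^2+C\|\phi\|_{H^1}^2,$$
where $C$ depends only on $N$ and $\kappa$.
\end{lemma}

\subsubsection{Step I: energy and entropy}

Lemma \ref{slater} with $\phi=\sqrt{\rho/N}$, times a fixed unit spin vector, gives $E(v)\le C$. Let $S=-\sum_jp_j\log p_j\ge0$. By our normalisation,
\begin{equation}\label{freeen}
E(v)=\langle\Psi,(T+W)\Psi\rangle-S/\beta .
\end{equation}
By (\ref{hardy}), $|\langle\Psi,W\Psi\rangle|\le\frac14\langle\Psi,T\Psi\rangle+C$. The Gibbs variational principle for the operator $T/4$ gives
$$S/\beta\le S/\beta_0\le\tfrac14\langle\Psi,T\Psi\rangle+\beta_0^{-1}\log\tr e^{-\beta_0T/4}.$$
Hence $E(v)\ge\frac12\langle\Psi,T\Psi\rangle-C$, and we conclude that
\begin{equation}\label{step1}
|E(v)|+S+\|\Psi\|_{H^1}+\|W\Psi\|\le C,\qquad H_v\ge E(v)\ge-C .
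\end{equation}

We also need a second moment. Let $\beta<\infty$. The $p_j$ are non-increasing, and $\sum_{j\le J}\langle\psi_j,T\psi_j\rangle\ge\sum_{j\le J}t_j$ for every $J$. Summation by parts gives $\sum_jp_jt_j\le\langle\Psi,T\Psi\rangle\le C$. If $p_j\ge j^{-4}$ then $\log^2p_j\le16\log^2j$. Otherwise $p_j\log^2p_j\le3\sqrt{p_j}\le3j^{-2}$. So by (\ref{weyl}),
$$\|(H_v-E(v))\Psi\|^2=\beta^{-2}\sum_jp_j\log^2p_j\le C .$$
For $\beta=\infty$ the left side is zero. Together with (\ref{step1}) this proves
\begin{equation}\label{H0}
\|H^0\Psi\|\le C .
\end{equation}
Finally, Lemma \ref{slater}, the lower bound on $E(v)$ and homogeneity give
\begin{equation}\label{weaklb}
\langle\phi,h\phi\rangle\ge-C\|\phi\|_{H^1}^2\qquad\text{for all }\phi\in H^1(\T;\C^q).
\end{equation}

\subsubsection{Step II: a lower bound for the one-particle operator}

We show that the $H^1$-norm in (\ref{weaklb}) can be replaced by the $L^2$-norm. Let $(\phi_k)_{k\ge0}$ be an orthonormal eigenbasis of $h$, with eigenvalues $\epsilon_0\le\epsilon_1\le\dots$. Write $\epsilon_0=-M$. We want an upper bound on $M$, so assume $M>0$.

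For one-particle vectors $f,g$ let $A(g,f)=\sum_i(|g\rangle\langle f|)_i$. This is $a^*(g)a(f)$ in terms of creation and annihilation operators, and its norm is at most $N\|f\|\|g\|$. The one-particle density matrix $\gamma$ is defined by $\langle f,\gamma g\rangle=\langle\Psi,A(g,f)\Psi\rangle$. Let $n=\langle\phi_0,\gamma\phi_0\rangle\in[0,1]$ be the occupation of the lowest orbital. We claim that
\begin{equation}\label{occ}
Mn^2\le C\qquad\text{and}\qquad M(1-n)\le C .
\end{equation}

For the first bound put $\xi=\gamma\phi_0$. The kernel of $\gamma$ is $N\int\Psi(x,z)\overline{\Psi(y,z)}dz$, where $x,y$ include spin and $z$ stands for all remaining variables. So $\|\xi\|_{H^k}\le N\|\Psi\|_{H^k}$ for $k=0,1,2$. In particular $\xi\in H^2$ and $\|\xi\|_{H^1}\le C$. Let $A=A(\phi_0,\xi)$, which preserves $H^2$. Each component of $\Psi$ is an eigenvector of $H_v$, so $\langle\Psi,[H_v,A]\Psi\rangle=0$. Also $[H^0,A]=A(h\phi_0,\xi)-A(\phi_0,h\xi)$, whose expectation is $-M\|\xi\|^2-\langle h\xi,\xi\rangle$. Therefore, by (\ref{weaklb}) and (\ref{step1}),
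$$M\|\xi\|^2\le-\langle\xi,h\xi\rangle+2\|A\|\|W\Psi\|\le C .$$
Since $\|\xi\|\ge n$, the first bound follows.

For the second bound we move a particle into the lowest orbital. Let $\Phi_k=A_k\Psi$ with $A_k=A(\phi_0,\phi_k)$, $k\ge1$. On $\mathfrak H$ the operators $n_k=A(\phi_k,\phi_k)$, $k\ge0$, are commuting projections with $\sum n_k=N$ and $\sum\epsilon_kn_k=H^0$. On Slater determinants of the $\phi_k$ one checks that
$$A_k^*A_k=(1-n_0)n_k,\qquad H^0A_k=A_k(H^0+\epsilon_0-\epsilon_k).$$
Summing over $k\ge1$ and using $(1-n_0)n_0=0$, we find $\sum_k\|\Phi_k\|^2=N(1-n)\le N$ and, by (\ref{H0}),
$$\sum_k\langle\Phi_k,H^0\Phi_k\rangle=\big\langle(1-n_0)\Psi,\big((N-1)H^0-NM\big)\Psi\big\rangle\le C-NM(1-n).$$
For the interaction we use the Cauchy--Schwarz inequality in the sum over $i$ that defines $A_k$, then Bessel's inequality in $k$, and then symmetry. This gives
$$\sum_k\langle\Phi_k,|W|\Phi_k\rangle\le N^2\int|W(x_1,\dots,x_N)|\,|\phi_0(x_1)|^2P(y,x_2,\dots,x_N)\,dy\,dx_1\cdots dx_N .$$
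Every term $w(x_i-x_j)$, $i<j$, of $W$ has $j\ge2$. Applying (\ref{hardy}) to $\sqrt P$ in the variable $x_j$ bounds its integral by $\kappa\|\Psi\|_{H^1}\le C$. No derivative falls on $\phi_0$ here. As $H_v\ge-C$, we arrive at
$$-C\le\sum_k\langle\Phi_k,H_v\Phi_k\rangle\le C-NM(1-n),$$
which proves (\ref{occ}).

Since $\max(n^2,1-n)\ge1/4$, it follows that $h\ge-C_0$ for a constant $C_0=C_0(L)$. On the full tensor product the operators $h_i+C_0$ are non-negative and commute. Hence $\|(h_1+C_0)\Psi\|\le\|(H^0+NC_0)\Psi\|$. With (\ref{H0}) we have shown
\begin{equation}\label{step2}
h\ge-C_0,\qquad\|h_1\Psi\|\le C .
\end{equation}

\subsubsection{Step III: a map into a sphere}

Regard $\Psi$ as an $\HH$-valued function on $\T$ and define
\begin{equation}\label{defs}
s=|\Psi|=\sqrt{\rho/N},\quad\omega=\Psi/s,\quad\ell=\nabla\log s,\quad f=h_1\Psi/s,\quad\tau=|\nabla\omega|^2 .
\end{equation}
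Then $\omega\in H^2(\T;\HH)$ takes values in the unit sphere, and $\tau\in L^3$. By (\ref{step2}) and $\rho\in\cR_L$,
\begin{equation}\label{data}
\|f\|_{L^2}+\|\Delta s/s\|_{L^2}+\|\ell\|_{L^4}\le C .
\end{equation}
The definition of $f$ reads
$$-\Delta\omega-2\ell\cdot\nabla\omega+(v-\Delta s/s)\omega=f .$$
From $|\omega|=1$ we get $(\omega,\partial_i\omega)=0$ and $(\omega,\partial_i\partial_j\omega)=-G_{ij}$, where $G_{ij}=(\partial_i\omega,\partial_j\omega)$ has trace $\tau$. Taking the inner product of the equation with $\omega$ gives
\begin{equation}\label{lps}
v=\frac{\Delta s}s-\tau+(f,\omega),
\end{equation}
a form of the identity of Levy, Perdew and Sahni \cite{LPS84}. Substituting it back,
$$-\Delta\omega=\tau\omega+r,\qquad r=2\ell\cdot\nabla\omega+f-(f,\omega)\omega,$$
where $(r,\omega)=0$ and $|r|^2\le8|\ell|^2\tau+2|f|^2$. For $r=0$ this is the harmonic map equation, and $h\ge-C_0$ plays the role of a stability inequality. As in \cite{SU84,KS24}, we test that inequality with $|\nabla\omega|=\sqrt\tau\in H^1$.

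Where $\tau>0$ we have $\partial_i\sqrt\tau=\tau^{-1/2}\sum_j(\partial_j\omega,\partial_i\partial_j\omega)$, and $\nabla\sqrt\tau=0$ almost everywhere on $\{\tau=0\}$. Only the part of $\partial_i\partial_j\omega$ orthogonal to $\omega$ contributes to this sum. Since $\sum_{ij}G_{ij}^2\ge\tau^2/3$, the Cauchy--Schwarz inequality gives
$$|\nabla\sqrt\tau|^2\le|\nabla^2\omega|^2-\tfrac13\tau^2 .$$
On the torus $\int|\nabla^2\omega|^2=\int|\Delta\omega|^2=\int(\tau^2+|r|^2)$. Using (\ref{step2}) and (\ref{lps}), we obtain
\begin{align*}
0&\le\int|\nabla\sqrt\tau|^2+(v+C_0)\tau\\
&\le-\frac13\int\tau^2+\int\Big(8|\ell|^2+\frac{|\Delta s|}s+|f|+C_0\Big)\tau+2\int|f|^2 .
\end{align*}
By (\ref{data}) this means $\|\tau\|^2\le C(1+\|\tau\|)$. As $\|\tau\|$ is finite, $\|\tau\|\le C$. Now (\ref{lps}) gives $\|v\|\le C$. \qed

\subsection{Inverting the forward map: proof of Theorem \ref{analytic}}

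We treat cases A) and B) together as far as possible. The following routine fact is proved in Section \ref{aux}.

\begin{proposition}\label{forward}
The set $\cU$ is open, and $(v,\alpha)\mapsto(E,\rho_{v,\alpha})$ is a real analytic map from $\cU$ to $\R\times\cR$.
\end{proposition}

\subsubsection{The forward map is a compact perturbation of the identity}

Fix $\alpha$ and absorb it into $w$. The map $\Theta(\rho)=\frac12\Delta\log\rho$ is an analytic diffeomorphism from $\cR$ onto $L^2_0$, because $H^2(\T)$ is a Banach algebra. Its inverse sends $g$ to $Ne^{2\Delta^{-1}g}/\int e^{2\Delta^{-1}g}$. Identity (\ref{lps}) holds for any normalisation of $v$, provided the density is positive. Since $\Theta(\rho)=\Delta s/s-|\ell|^2$, it gives
\begin{equation}\label{IK}
\Theta(\rho_v)=v+K(v),\qquad K(v)=\tau-(f,\omega)-|\ell|^2,
\end{equation}
in the notation (\ref{defs}).

\begin{lemma}\label{compact}
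Let $(v_n,\alpha)\in\cU$ with $\sup_n\|v_n\|<\infty$ and $\inf_n\min\rho_{v_n}>0$. Then $K(v_n)$ has a subsequence that converges in $L^2$.
\end{lemma}

\begin{proof}
We pass to subsequences freely, and assume $v_n\to v$ weakly. Let $\Psi_n$ encode the equilibrium state of $v_n$. In case B) it has a single component. By (\ref{psiH2}) the $\Psi_n$ are bounded in $H^2$, so by Rellich's theorem we may assume that each component converges in $H^1$. We may also assume that $E(v_n)$ and each eigenvalue $\lambda_{j,n}$ converge. By (\ref{weyl}) and (\ref{eig}), the tails $\sum_{j>J}p_{j,n}(1+\lambda_{j,n})^2$ tend to zero as $J\to\infty$, uniformly in $n$. Hence $\Psi_n$ converges in $H^1$ and $H_{v_n}\Psi_n$ converges in $L^2$. By (\ref{hardy}), $H_n^0\Psi_n=(H_{v_n}-W)\Psi_n$ converges in $L^2$ too.

We next show that $h_{n,1}\Psi_n$ converges, where $h_n=-\Delta+v_n$. Choose $M$ with $h_n+M\ge1$ and $h+M\ge1$, and let $R_n=(h_n+M)^{-1}$ and $R=(h+M)^{-1}$. For $g\in L^2$ the functions $R_ng$ are bounded in $H^2$, hence relatively compact in $C(\T)$. Every limit point $\phi$ solves $(h+M)\phi=g$. So $R_n\to R$ strongly, and therefore $e^{-th_n}\to e^{-th}$ strongly for each $t>0$. By dominated convergence,
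$$Z_n=(H_n^0+NM)^{-1}=\int_0^\infty\big(e^{-t(h_n+M)}\big)^{\otimes N}dt$$
converges strongly on the full tensor product. The operators $Q_n=(h_{n,1}+M)Z_n$ are contractions and satisfy $Q_nR_{n,1}=Z_n$, where the index $1$ again means acting on the first particle. Thus $Q_nR_1=Z_n+Q_n(R_1-R_{n,1})$ converges strongly. The range of $R_1$ is dense, so $Q_n$ converges strongly. Consequently
$$(h_{n,1}+M)\Psi_n=Q_n(H_n^0+NM)\Psi_n$$
converges in $L^2$.

Finally, by interpolation $\Psi_n$ converges in $H^{7/4}(\T;\HH)$, hence uniformly and in $W^{1,4}(\T;\HH)$. As $|\Psi_n|$ is bounded below, $\omega_n$ converges uniformly, $\nabla\omega_n$ and $\ell_n$ converge in $L^4$, and $f_n$ converges in $L^2$. The lemma follows from (\ref{IK}).
\end{proof}

\subsubsection{Local inversion}

Let $(v,\alpha)\in\cU$ and let $B$ be the unit ball of $L^2_0$. By Proposition \ref{forward} and (\ref{IK}), $K$ is analytic near $v$. By Lemma \ref{compact}, the set $t^{-1}(K(v+tB)-K(v))$ is relatively compact for small $t>0$. Every point of $DK(v)B$ lies within distance $O(t)$ of this set. So $DK(v)B$ is totally bounded, that is, $DK(v)$ is compact.

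Let $\chi=-D_v\rho_{v,\alpha}$ be the response operator. Apply (\ref{coercive}) and (\ref{sym}) to $v'=v+tu$, divide by $t^2$ and let $t\to0$. We get
\begin{equation}\label{chi}
\int u\,\chi u\ge c\|u\|_{H^{-1}}^2\qquad\text{for all }u\in L^2_0 .
\end{equation}
Hence $I+DK(v)=-D\Theta(\rho_v)\chi$ is injective on $L^2_0$. By the Fredholm alternative it is invertible, and so $\chi$ is an isomorphism from $L^2_0$ onto $H^2\cap L^2_0$.

The analytic inverse function theorem now shows that $(v,\alpha)\mapsto(\rho_{v,\alpha},\alpha)$ is a local analytic diffeomorphism at every point of $\cU$. It is injective by (\ref{coercive}) and (\ref{sym}). So it is an analytic diffeomorphism onto an open set. This proves part B).

\subsubsection{Surjectivity at positive temperature}

Let $\beta<\infty$ and fix $\alpha$. The range of $v\mapsto\rho_v$ is open and non-empty. Since $\cR$ is connected, it remains to show that the range is closed in $\cR$. Suppose $\rho_{v_n}\to\rho\in\cR$ in $H^2$. Then all $\rho_{v_n}$ lie in one set $\cR_L$, so $(v_n)$ is bounded in $L^2$ by Theorem \ref{apriori}. By Lemma \ref{compact},
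$$v_n=\Theta(\rho_{v_n})-K(v_n)$$
converges in $L^2$ along a subsequence, say to $v$. By continuity $\rho=\rho_v$.

\subsubsection{The two-sided estimate}

The first inequality in (\ref{twosided}) is Theorem \ref{t1}. For the second, Theorem \ref{apriori} allows us to work in a fixed ball of $L^2_0$. As in the proof of Theorem 11 in \cite{N24}, we split the integral in (\ref{pseudo}) at $\beta/2$ and find
$$b_{jk}\le C\Big(\frac{e^{-\beta\lambda_j/2}}{1+\lambda'_k}+\frac{e^{-\beta\lambda'_k/2}}{1+\lambda_j}\Big).$$
By (\ref{gap}) and (\ref{sym}), $E(v')-E(v)$ lies between $\int u\rho'$ and $\int u\rho$, so its modulus is at most $C\|u\|_{H^{-1}}$. Since products map $H^1\times H^2$ to $H^1$, it follows that $|\langle\Phi,U\psi\rangle|\le C\|u\|_{H^{-1}}\|\Phi\|_{H^1}\|\psi\|_{H^2}$. By duality and (\ref{kato}),
$$\sum_k\frac{|\langle\psi'_k,U\psi_j\rangle|^2}{1+\lambda'_k}\le C\|u\|_{H^{-1}}^2(1+\lambda_j)^2,$$
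and the same holds with the two bases exchanged. Now (\ref{squares}), (\ref{weyl}) and (\ref{eig}) give $\int u(\rho-\rho')\le C\|u\|_{H^{-1}}^2$. Passing to the derivative, $\int u\,\chi u\le C\|u\|_{H^{-1}}^2$ throughout the ball.

By (\ref{gap}) the derivative of $E$ at $v$ is $\rho_v$, so $\chi=-D^2E$ is symmetric. It is non-negative by (\ref{chi}). The Cauchy--Schwarz inequality for this form gives $\|\chi u\|_{H^1}\le C\|u\|_{H^{-1}}$. Integrating along the segment from $v$ to $v'$ completes the proof of Theorem \ref{analytic}. \qed

\subsection{Proofs of the corollaries}

\subsubsection{Proof of Corollary \ref{cF}}

If $\rho$ is an equilibrium density of $v$, then (\ref{gap}) shows that the supremum defining $F$ is attained at $v$. On the image of $\cU$ we therefore have $F(\rho,\alpha)=E(v(\rho,\alpha))-\int v(\rho,\alpha)\rho$, which is analytic. Since $D_vE=\rho$, its derivative in $\rho$ is $-v(\rho,\alpha)$. This proves A).

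For B) we drop $\alpha$ from the notation and write $E=E_\infty$. The lower bound follows from $F(\rho')\ge E(v)-\int v\rho'$ and $F(\rho)=E(v)-\int v\rho$.

For the upper bound, let $v_\beta\in L^2_0$ be the potential whose Gibbs state $\Psi_\beta$ at inverse temperature $\beta\in[\beta_0,\infty)$ has density $\rho'$. It exists by Theorem \ref{analytic}A). Theorem \ref{apriori} gives $\|v_\beta\|,\|v\|\le C$, and by (\ref{step1}) the entropy of $\Psi_\beta$ is at most $C$. Using $\Psi_\beta$ as a trial state for each potential in the definition of $F$, and then $E_\beta\le E$, we get
$$F(\rho')\le\langle\Psi_\beta,(T+W)\Psi_\beta\rangle\le E(v_\beta)-\int v_\beta\rho'+C/\beta .$$
Put $u=v_\beta-v$. By (\ref{coercive}) at zero temperature, the right side is at most
$$E(v)-\int v\rho'+\int u(\rho-\rho')-c\|u\|_{H^{-1}}^2+\frac C\beta\ \le\ E(v)-\int v\rho'+C\|\rho-\rho'\|_{H^1}^2+\frac C\beta .$$
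Let $\beta\to\infty$. \qed

\subsubsection{Proof of Corollary \ref{cnoise}}

A maximiser exists because the objective is concave and continuous and the ball is weakly compact. Comparing its values at $\tilde v$ and at $v$ gives $\cD\le\int(\tilde v-v)(\rho-\tilde\rho)$, where $\cD$ is formed with $v'=\tilde v$. Now apply (\ref{coercive}). \qed

\subsubsection{Proof of Corollary \ref{cKS}}

By Theorem \ref{analytic}A), $\Lambda(y)=v(\rho_{y,0},1)$ is an analytic diffeomorphism of $L^2_0$, and $v_{Hxc}(\rho_{y,0})=y-\Lambda(y)$. The Kohn--Sham equation reads $\Lambda(y)=v$, which proves the first claim. The iteration is $y\mapsto y+t(v-\Lambda(y))$.

Let $\chi_0,\chi_1$ be the response operators at $(y_*,0)$ and $(v,1)$. Then $D\Lambda(y_*)=\chi_1^{-1}\chi_0$, and by (\ref{IK}) this operator is the identity plus a compact operator. Every point $\mu\ne1$ of its spectrum is thus an eigenvalue, so $\chi_0u=\mu\chi_1u$ for some complex $u\ne0$. Pairing with $\bar u$ and using symmetry and (\ref{chi}) shows that $\mu>0$. The spectrum is therefore a compact subset of $(0,\infty)$. For small $t>0$ the operator $I-tD\Lambda(y_*)$ has spectral radius less than one. In an equivalent norm the iteration is then a contraction near $y_*$. \qed

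\subsection{Proofs of auxiliary results}\label{aux}

\subsubsection{Proof of Lemma \ref{slater}}

Let $m(t)$ be the integral of $|\phi|^2$ over the slice $x^{(1)}=t$, and let $\theta(t)=2\pi\int_0^tm$. The functions $e^{ik\theta(x^{(1)})}\phi(x)$, $k=1,\dots,N$, are periodic. The substitution $t\mapsto\theta(t)$ shows that they are orthonormal. Since $\|m\|_\infty\le1+\int|m'|\le1+2\|\nabla\phi\|$, their $H^1$-norms are at most $C\|\phi\|_{H^1}$. Their Slater determinant $\Phi$ has density $N|\phi|^2$, and by (\ref{hardy}) it satisfies $\langle\Phi,(T+W)\Phi\rangle\le C\|\phi\|_{H^1}^2$. The lemma follows from $E(v)\le\inf\operatorname{spec}H_v\le\langle\Phi,H_v\Phi\rangle$. \qed

\subsubsection{Proof of Proposition \ref{forward}}

Let $\mathfrak X$ be the Banach space of operators $\Gamma$ on $\mathfrak H$ for which $(1+T)\Gamma(1+T)$ is trace class. By the singular value decomposition such an operator is a sum $\sum_k|\phi_k\rangle\langle\phi'_k|$ with $\sum_k\|\phi_k\|_{H^2}\|\phi'_k\|_{H^2}\le C\|\Gamma\|_{\mathfrak X}$. So taking the density is a bounded linear map from $\mathfrak X$ to $H^2(\T)$.

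Fix $(v_0,\alpha_0)\in\cU$, with Hamiltonian $H_*$ and lowest eigenvalue $E_*$. In case A) let $\mathcal C$ be the boundary of the sector $|\arg(z-E_*+1)|\le\pi/4$. In case B) let $\mathcal C$ be a small circle around $E_*$. The operators $(1+T)(z-H_*)^{-1}$ and $(z-H_*)^{-1}(1+T)$ are bounded uniformly in $z\in\mathcal C$.

For complex $(v,\alpha)$ write the Hamiltonian as $H=H_*+Y$. Both $Y(1+T)^{-1}$ and $(1+T)^{-1}Y$ have norm at most $C(\|v-v_0\|+|\alpha-\alpha_0|)$. By the Neumann series, $(1+T)(z-H)^{-1}$ and $(z-H)^{-1}(1+T)$ are holomorphic near $(v_0,\alpha_0)$, with bounds uniform in $z\in\mathcal C$. Let $m=2N$ and
$$J=\frac1{2\pi i}\int_{\mathcal C}g(z)(z-H)^{-1}dz,$$
where $g(z)=e^{-\beta z/(m+2)}$ in case A) and $g=1$ in case B). Then $(1+T)J$ and $J(1+T)$ are holomorphic in operator norm. By (\ref{weyl}), $(1+T)^{-1}$ lies in the Schatten class of order $m$, so $J$ is holomorphic with values in that class. By H\"older's inequality for Schatten norms,
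$$(1+T)J^{m+2}(1+T)=[(1+T)J]\,J^m\,[J(1+T)]$$
is holomorphic in trace norm. Thus $J^{m+2}$ is holomorphic with values in $\mathfrak X$.

For real parameters in case A), $J^{m+2}=e^{-\beta H}$. In case B) the eigenvalues of $H$ vary continuously, so the ground state stays simple and $J^{m+2}=J$ is the projection onto it, with $E=\tr(HJ)$. In both cases $E$ and $\rho\in H^2$ are analytic. In case B) positivity of the density persists by continuity, so $\cU$ is open.

It remains to see that Gibbs densities are strictly positive. If $\rho(x_0)=0$, then every eigenvector $\psi_j$ vanishes at $x_1=x_0$, because all $p_j$ are positive. Evaluation at $x_1=x_0$ is continuous on $H^2\cap\mathfrak H$, and the $\psi_j$ span a dense subspace of this space. So every element of $H^2\cap\mathfrak H$ would vanish at $x_1=x_0$. This is false for a Slater determinant of plane waves, whose density is constant. \qed

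\begin{thebibliography}{99}

\bibitem{C26} \'E.~Canc\`es, T.~Duez, J.~van Gog, A.~B.~Lauritsen, M.~Lewin, J.~Oldenburg and J.~Toulouse. Variational and geometric time-dependent density-functional theory of electronic systems. arXiv:2611.21431.

\bibitem{CL25} T.~Carvalho Corso and A.~Laestadius. A quantitative Hohenberg--Kohn theorem and the unexpected regularity of density functional theory in one spatial dimension. arXiv:2512.04726.

\bibitem{CCR85} J.~T.~Chayes, L.~Chayes and M.~B.~Ruskai. Density functional approach to quantum lattice systems. \emph{J. Stat. Phys.} 38 (1985).

\bibitem{DR03} P.~Degond and C.~Ringhofer. Quantum moment hydrodynamics and the entropy principle. \emph{J. Stat. Phys.} 112 (2003).

\bibitem{DP22} R.~Duboscq and O.~Pinaud. A constrained optimization problem in quantum statistical physics. \emph{J. Funct. Anal.} 282 (2022).

\bibitem{DLS78} F.~J.~Dyson, E.~H.~Lieb and B.~Simon. Phase transitions in quantum spin systems with isotropic and nonisotropic interactions. \emph{J. Stat. Phys.} 18 (1978).

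\bibitem{E10} H.~Eschrig. $T>0$ ensemble-state density functional theory via Legendre transform. \emph{Phys. Rev. B} 82 (2010).

\bibitem{Ga11} G.~P.~Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed. Springer, 2011.

\bibitem{G19} L.~Garrigue. Hohenberg--Kohn theorems for interactions, spin and temperature. \emph{J. Stat. Phys.} 177 (2019).

\bibitem{G21} L.~Garrigue. Some properties of the potential-to-ground state map in quantum mechanics. \emph{Comm. Math. Phys.} 386 (2021).

\bibitem{GL93} A.~G\"orling and M.~Levy. Correlation-energy functional and its high-density limit obtained from a coupling-constant perturbation expansion. \emph{Phys. Rev. B} 47 (1993).

\bibitem{H81} J.~E.~Harriman. Orthonormal orbitals for the representation of an arbitrary density. \emph{Phys. Rev. A} 24 (1981).

\bibitem{HK64} P.~Hohenberg and W.~Kohn. Inhomogeneous electron gas. \emph{Phys. Rev.} 136 (1964).

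\bibitem{KS24} M.~Karpukhin and D.~Stern. Existence of harmonic maps and eigenvalue optimization in higher dimensions. \emph{Invent. Math.} 236 (2024).

\bibitem{K83} W.~Kohn. $v$-representability and density functional theory. \emph{Phys. Rev. Lett.} 51 (1983).

\bibitem{KS65} W.~Kohn and L.~J.~Sham. Self-consistent equations including exchange and correlation effects. \emph{Phys. Rev.} 140 (1965).

\bibitem{KETH14} S.~Kvaal, U.~Ekstr\"om, A.~M.~Teale and T.~Helgaker. Differentiable but exact formulation of density-functional theory. \emph{J. Chem. Phys.} 140 (2014).

\bibitem{La07} P.~E.~Lammert. Differentiability of Lieb functional in electronic density functional theory. \emph{Int. J. Quantum Chem.} 107 (2007).

\bibitem{LPS84} M.~Levy, J.~P.~Perdew and V.~Sahni. Exact differential equation for the density and ionization energy of a many-particle system. \emph{Phys. Rev. A} 30 (1984).

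\bibitem{LLS} M.~Lewin, E.~H.~Lieb and R.~Seiringer. Universal functionals in density functional theory. arXiv:1912.10424.

\bibitem{L83} E.~H.~Lieb. Density functionals for Coulomb systems. \emph{Int. J. Quantum Chem.} 24 (1983).

\bibitem{MP10} F.~M\'ehats and O.~Pinaud. An inverse problem in quantum statistical physics. \emph{J. Stat. Phys.} 140 (2010).

\bibitem{M65} N.~D.~Mermin. Thermal properties of the inhomogeneous electron gas. \emph{Phys. Rev.} 137 (1965).

\bibitem{N24} R.~Nickl. Consistent inference for diffusions from low frequency measurements. \emph{Ann. Statist.} 52 (2024). arXiv:2210.13008.

\bibitem{O26} OpenAI. A Coulomb ground-state density without Kohn--Sham ensemble representation. Preprint, github.com/openai/math, 2026.

\bibitem{PLTR19} M.~Penz, A.~Laestadius, E.~I.~Tellgren and M.~Ruggenthaler. Guaranteed convergence of a regularized Kohn--Sham iteration in finite dimensions. \emph{Phys. Rev. Lett.} 123 (2019); erratum 125 (2020).

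\bibitem{RS75} M.~Reed and B.~Simon. \emph{Methods of Modern Mathematical Physics II}. Academic Press, 1975.

\bibitem{RG84} E.~Runge and E.~K.~U.~Gross. Density-functional theory for time-dependent systems. \emph{Phys. Rev. Lett.} 52 (1984).

\bibitem{SU84} R.~Schoen and K.~Uhlenbeck. Regularity of minimizing harmonic maps into the sphere. \emph{Invent. Math.} 78 (1984).

\bibitem{S24} S.~M.~Sutter, M.~Penz, M.~Ruggenthaler, R.~van Leeuwen and K.~J.~H.~Giesbertz. Solution of the $v$-representability problem on a one-dimensional torus. \emph{J. Phys. A} 57 (2024).

\bibitem{S25} S.~M.~Sutter, M.~Penz, M.~Ruggenthaler, R.~van Leeuwen and K.~J.~H.~Giesbertz. $v$-representability on a one-dimensional torus at elevated temperatures. arXiv:2508.07784.

\bibitem{WSBW13} L.~O.~Wagner, E.~M.~Stoudenmire, K.~Burke and S.~R.~White. Guaranteed convergence of the Kohn--Sham equations. \emph{Phys. Rev. Lett.} 111 (2013).

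\end{thebibliography}

\end{document}
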